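\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\R{\mathbb R}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfN}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
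\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cro}{cr}
\allowdisplaybreaks[4]

\begin{document}
\title[Finitely generated $q$-deformed Araki-Woods factors]{Isomorphism and non-isomorphism of finitely generated $q$-deformed Araki-Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hiai's $q$-deformed Araki-Woods von Neumann algebras with at least two generators are factors. When the number of generators is finite, it has been an open problem whether they are always isomorphic to their free counterparts. We show that they are not, and we find the order of magnitude of $q$ at which the change occurs. The $q$-Gaussian factor on $d$ generators is isomorphic to $L(\F_d)$ if $q^2d<1$. It is not isomorphic to any free group factor if $q^2d$ exceeds a constant, which is uniform for $q$ in compact subsets of $(-1,1)$. We prove both statements in a non tracial form.
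\end{abstract}
\maketitle

\section{Introduction}

Voiculescu's free Gaussian functor produces the free group factor $L(\F_d)$ from the real Hilbert space $\R^d$. Bo\.zejko and Speicher \cite{BS} deformed it by a parameter $q\in(-1,1)$, obtaining the $q$-Gaussian algebras $\Gamma_q(\R^d)''$. Shlyakhtenko \cite{Shl} deformed it by an orthogonal representation $(U_t)$ of $\R$, obtaining the free Araki-Woods factors. Hiai \cite{Hiai} performed both deformations at once. His algebras $\Gamma_q(\CH_\R,U_t)''$ are the subject of this paper.

The first question about them was factoriality, for $\dim\CH_\R\geq2$. Ricard \cite{Ric} settled the tracial case. Bikram and Mukherjee \cite{BM} proved that $\Gamma_q(\CH_\R,U_t)''$ is a factor whenever $(U_t)$ fixes a non zero vector (see also \cite{SW}). After further progress in \cite{BMRW}, Kumar, Skalski and Wasilewski \cite{KSW} removed this hypothesis and determined the type, using the conjugate variables of Miyagawa and Speicher \cite{MS}. The factors are now also known to be strongly solid \cite{DT,Iso}.

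It remains to decide which factors they are. For infinite dimensional $\CH_\R$, Caspers \cite{Cas}, building on \cite{BCKW}, distinguished the $q$-Gaussian factors with $q\neq0$ from the free one. Ding and Tan \cite{DT} obtained non tracial versions, and Ding and Yang \cite{DY} showed that $q$ is an invariant in the tracial case. The obstructions used there vanish in finite dimensions. In that setting, Guionnet and Shlyakhtenko \cite{GS} and Nelson \cite{Nel} proved isomorphism with the free case when $|q|$ is below a small constant depending on $(\CH_\R,U_t)$. Outside this perturbative regime the problem has been open, even for $q$-Gaussian factors; see the introductions of \cite{MS} and \cite{DY}. Our main result is the following.

\begin{Theorem}\label{Main}
Let $t\mapsto U_t=A^{it}$ be an orthogonal representation of $\R$ on a real Hilbert space $\CH_\R$ with $2\leq\dim\CH_\R<\infty$. Let $d$ be the dimension of its subspace of fixed vectors.
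\begin{enumerate}
\item If $q^2\norm{A}^2\Tr(A)<1$, there is an isomorphism of $C^*$-algebras $\Gamma_q(\CH_\R,U_t)\cong\Gamma_0(\CH_\R,U_t)$ which preserves the vacuum states. It extends to the von Neumann algebras.
\item For every $q_0\in(0,1)$ there is a constant $K(q_0)$ with the following property. If $|q|\leq q_0$ and $q^2d\geq K(q_0)$, then $\Gamma_q(\CH_\R,U_t)''$ is a factor which is not isomorphic to any free Araki-Woods factor or to any interpolated free group factor.
\end{enumerate}
\end{Theorem}

For the trivial representation, the two conditions differ only by a constant.

\begin{Corollary}\label{Tracial}
Let $d\geq2$. If $q^2d<1$, then $\Gamma_q(\R^d)''\cong L(\F_d)$. If $|q|\leq q_0<1$ and $q^2d\geq K(q_0)$, then $\Gamma_q(\R^d)''\not\cong L(\F_r)$ for all $1<r\leq\infty$. In particular, for every $q\neq0$, only finitely many of the factors $\Gamma_q(\R^d)''$ are free group factors.
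\end{Corollary}

Thus, for $0<|q|<1/\sqrt2$, the isomorphism class of $\Gamma_q(\R^d)''$ depends on $d$. This contrasts with the recently announced isomorphism of the free group factors \cite{OAI}, which we do not use. We do not determine the exact threshold; see Rem.~\ref{Open}.

For (1), we integrate a vector field that transports the vacuum state as $q$ varies. Free transport along a path of states appears in \cite{DGS}. Our vector field is explicit. It is built from the derivative of the kernel $z^{\sfN}$, where $\sfN$ is the number operator; the kernel $q^{\sfN}$ already underlies \cite{Dab,GS,Nel}. We also need a form of the formula of \cite{MS} for the difference quotient of a Wick word.

For (2), let $x_1,\dots,x_d$ be $q$-Gaussian generators scaled by $d^{-1/2}$. The map $\zeta\mapsto\sum_jx_j\zeta x_j$ is within $O(d^{-1/2})$ of $q^{\sfN}$, a fact which goes back to \cite{BKS} and is exploited in \cite{BCKW,Cas,DY}. So $\sum_jx_jx_ix_j$ is close to $qx_i$. The new point is that, for large $q^2d$, the $x_i$ can be perturbed to elements satisfying an \emph{exact} cubic relation. Such elements are rigid, by an estimate in the spirit of Garland \cite{Gar} and \.Zuk \cite{Zuk}. We play this against the malleable deformation of a free group factor, following the strategy of Popa \cite{Popa} and Peterson \cite{Pet}.

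The paper is arranged as follows. In \S\ref{Prelim} we recall Hiai's construction and the calculus of Wick words. Part (1) is proved in \S\ref{Transport}, on which the later sections do not depend. The cubic relation is solved in \S\ref{Cubic}. In \S\ref{Rigidity} we show that such solutions cannot exist in $L(\F_\infty)$, and in \S\ref{NonIso} we deduce part (2).

\section{Preliminaries}\label{Prelim}

Throughout, $\CH_\R$ is finite dimensional and inner products are linear in the second variable. In this section, $C$ and $c$ denote positive constants depending only on a bound $q_0<1$ for $|q|$.

\subsection{Hiai's Construction}
We follow \cite{Hiai}. Let $\CH$ be the complexification of $\CH_\R$ with the inner product $\langle f,g\rangle_U=\langle\frac{2}{1+A^{-1}}f,g\rangle$. Let $S$ be the conjugation of $\CH$ fixing $\CH_\R$. Then $S^*S=A^{-1}$, and $A$ and $A^{-1}$ have the same eigenvalues. The bilinear form $B(f,g)=\langle Sf,g\rangle_U$ satisfies
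\begin{equation}\label{KMS}
B(f,g)=B(g,A^{-1}f),\qquad \overline{B(f,g)}=B(Sg,Sf).
\end{equation}

Let $P_n=\sum_{\sigma\in S_n}q^{\mathrm{inv}(\sigma)}\sigma$ act on $\CH^{\otimes n}$, and let $\CH_n$ denote $\CH^{\otimes n}$ with the inner product $\langle\xi,\eta\rangle_q=\langle\xi,P_n\eta\rangle$. The $q$-Fock space is $\CF_q(\CH)=\bigoplus_{n\geq0}\CH_n$, with $\CH_0=\C\Omega$. Its subspace of finite tensors is $\CF_{fin}$, and $\sfN$ acts as $n$ on $\CH_n$.

With $c_q(f)$ the left creation operator, put $s(f)=c_q(f)+c_q(Sf)^*$. These operators generate the unital $C^*$-algebra $\Gamma_q(\CH_\R,U_t)$ and the von Neumann algebra $M_q=\Gamma_q(\CH_\R,U_t)''$. The vacuum state $\varphi=\varphi_q$ is faithful on $M_q$, and
\begin{equation}\label{Moments}
\varphi_q(s(f_1)\cdots s(f_n))=\sum_{\CV}q^{\cro(\CV)}B_\CV,\qquad B_\CV=\prod_{\{i<j\}\in\CV}B(f_i,f_j).
\end{equation}
Here $\CV$ runs over the pair partitions and $\cro(\CV)$ is the number of crossings. If $f$ is fixed by $(U_t)$, then $s(f)$ lies in the centralizer $M_q^\varphi$.

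\subsection{Products of Wick Words}
For $\xi\in\CF_{fin}$, let $W(\xi)$ be the unique polynomial in the $s(f)$ with $W(\xi)\Omega=\xi$. Extend $S$ by $S(f_1\otimes\cdots\otimes f_n)=Sf_n\otimes\cdots\otimes Sf_1$, so that $W(\xi)^*=W(S\xi)$. On $\CH_k\times\CH_k$ put $B_k(\xi,\eta)=\langle S\xi,\eta\rangle_q$. Since $S^*S=(A^{-1})^{\otimes k}$ on $\CH_k$, the norm of $B_k$ is
\begin{equation}\label{NormB}
\norm{A}^{k/2}\text{ as a bilinear form},\qquad \Tr(A)^{k/2}\text{ as a functional on }\CH_k\otimes\CH_k.
\end{equation}
We will often use an elementary fact. If two vectors in Hilbert tensor products are contracted against each other along a bilinear form, the norm of the result is at most the product of the three norms.

One has $P_{a+b}=(P_a\otimes P_b)R_{a,b}$, where
\[
R_{a,b}(f_1\otimes\cdots\otimes f_{a+b})=\sum_{|I|=a}q^{\#\{(i,j)\in I\times I^c:\ i>j\}}f_I\otimes f_{I^c}.
\]
Thus $R_{a,b}$ is the adjoint of the concatenation map $\CH_a\otimes\CH_b\to\CH_{a+b}$. The following inequalities are known; see \cite{BS,Nou} for the upper bounds and \cite[Thm.~1]{Boz} for the lower bound:
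\begin{equation}\label{Known}
P_{a+b}\leq C\,P_a\otimes P_b,\qquad c\,P_a\otimes1\leq P_{a+1}\leq(1-|q|)^{-1}P_a\otimes1.
\end{equation}
In particular, concatenation and $R_{a,b}$ are bounded uniformly in $a$ and $b$.

We write $\alpha_1\otimes\alpha_2$ for the image of $\alpha$ under $R_{a,b}$, suppressing sums. Likewise, $\alpha_1\otimes\alpha_2\otimes\alpha_3$ is its image under the adjoint of a triple concatenation. By adjointness, for $\beta\in\CH_r$ and $\gamma\in\CH_t$,
\begin{equation}\label{Split}
B_{r+t}(\alpha,\beta\otimes\gamma)=B_r(\alpha_2,\beta)B_t(\alpha_1,\gamma).
\end{equation}
The Wick formula (\cite[Prop.~2.7]{BKS}, \cite[Lemma 3.1]{Hiai}) reads
\begin{equation}\label{Double}
W(\alpha)\gamma=\sum_kB_k(\alpha_2,\gamma_1)\,\alpha_1\otimes\gamma_2.
\end{equation}
Applying it twice and using Eq.~\eqref{Split} gives, for $\beta\in\CH_m$,
\begin{equation}\label{Triple}
W(\alpha)W(\beta)\gamma=\sum_{r,s,t}q^{t(m-r-s)}B_r(\alpha_3,\beta_1)B_s(\beta_3,\gamma_1)B_t(\alpha_2,\gamma_2)\,\alpha_1\otimes\beta_2\otimes\gamma_3;
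\end{equation}
compare \cite[\S4]{CIW}. The power of $q$ comes from moving $\gamma_2$ past $\beta_2$. We call the summand the \emph{$(r,s,t)$-term}. Its degree is the total degree minus $2(r+s+t)$.

\subsection{Two Technical Facts}
Let $\jmath_k$ reverse the order of the factors of $\CH^{\otimes k}$. It commutes with $P_k$, so it is unitary on $\CH_k$. Part (1) below is the familiar antipode identity for the braided tensor algebra.

\begin{Lemma}\label{Antipode}
The following hold.
\begin{enumerate}
\item $\sum_{k=0}^n(-1)^kq^{\binom k2}(\jmath_k\otimes1)R_{k,n-k}=0$ for $n\geq1$.
\item $P_a\otimes P_b\leq CP_{a+b}$ for all $a,b$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(1)$ On an elementary tensor, the left side is a sum over subsets $I\subseteq\{1,\dots,n\}$. If $1\notin I$, then $I$ and $I\cup\{1\}$ give the same tensor with opposite signs. The powers of $q$ agree, because $\binom{k+1}2=\binom k2+k$.

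$(2)$ Put $Q_k=(-1)^{k-1}q^{\binom k2}\jmath_kP_k^{-1}$. On the ordinary tensor product it is self-adjoint, and $\norm{Q_k}\leq|q|^{\binom k2}c^{-k}$ by Eq.~\eqref{Known}. Multiplying (1) on the right by $P_n^{-1}$ gives $P_n^{-1}=\sum_{k\geq1}Q_k\otimes P_{n-k}^{-1}$. Hence $P_n^{-1}$ is the sum of $Q_{n_1}\otimes\cdots\otimes Q_{n_l}$ over all compositions of $n$. Sorting the compositions of $a+b$ by the block, if any, which contains both $a$ and $a+1$, we get
\[
P_{a+b}^{-1}=P_a^{-1}\otimes P_b^{-1}+\sum_{i=1}^a\sum_{j=1}^bP_{a-i}^{-1}\otimes Q_{i+j}\otimes P_{b-j}^{-1}.
\]
By Eq.~\eqref{Known} and its mirror image, the $(i,j)$ summand is at most
\[
\norm{Q_{i+j}}(1-|q|)^{-i-j}P_a^{-1}\otimes P_b^{-1}.
\]
These coefficients are summable, so $P_{a+b}^{-1}\leq CP_a^{-1}\otimes P_b^{-1}$.
\end{proof}

\section{Transport in the Parameter $q$}\label{Transport}

In this section we prove Thm.~\ref{Main}(1). Put $\Lambda=\norm A$ and $D=\Tr(A)$. Fix a compact interval $I\ni0$ and numbers $\rho,\theta_0,\theta_1$ with
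\[
\max_{q\in I}|q|\sqrt D<\rho<\Lambda^{-1},\qquad\tfrac12\log\Lambda<\theta_0<\theta_1<-\tfrac12\log\rho.
\]
Every $q$ with $q^2\Lambda^2D<1$ lies in such an interval. Constants may now depend on these data and on $\CH$, but not on $q\in I$.

Let $\CP$ be the free unital $*$-algebra on symbols $s(f)$, linear in $f\in\CH$, with $s(f)^*=s(Sf)$. For each $q$, the map $X\mapsto X\Omega$ is a bijection $\CP\to\CF_{fin}$. Its inverse $W_q$ sends $f_1\otimes\cdots\otimes f_n$ to $s(f_1)\cdots s(f_n)$ plus terms of lower degree. Put $\xi\star_q\eta=W_q(\xi)\eta$. The maps $\varphi_q$, $W_q$ and $\star_q$ are polynomial in $q$ on each fixed argument, and a dot denotes $\frac d{dq}$.

For $\theta\in[\theta_0,\theta_1]$, let $\CB_{q,\theta}$ be the completion of $\CF_{fin}$ in the norm
\[
\norm\xi_{q,\theta}=\sum_ne^{\theta n}\Vert\xi^{(n)}\Vert_q,
\]
where $\xi^{(n)}$ is the component in $\CH_n$. The $k$-th term of Eq.~\eqref{Double} has norm at most $C\Lambda^{k/2}\norm\alpha_q\norm\gamma_q$. Hence $\star_q$ is a bounded product on $\CB_{q,\theta}$. For the same reason, $\norm{W_q(\alpha)}\leq C(n+1)\Lambda^{n/2}\norm\alpha_q$ for $\alpha\in\CH_n$. So $W_q$ extends to a bounded homomorphism $\CB_{q,\theta}\to\Gamma_q(\CH_\R,U_t)$.

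Define operators on $\CF_{fin}\otimes\CF_{fin}$ by
\[
\sfc_k(\alpha\otimes\gamma)=B_k(\alpha_2,\gamma_1)\,\alpha_1\otimes\gamma_2,\qquad
\tilde\sfc_k(\alpha\otimes\gamma)=B_k(\alpha_2,\jmath_k\gamma_1)\,\alpha_1\otimes\gamma_2.
\]
Their norms are at most $CD^{k/2}$, by Eq.~\eqref{NormB}. Put $\sfC(z)=\sum_kz^k\sfc_k$. We let these operators act on the outer factors of $\CF_{fin}\otimes\CH\otimes\CF_{fin}$.

Let $\partial:\CP\to\CP\otimes\CH\otimes\CP$ be the derivation with $\partial s(f)=1\otimes f\otimes1$, and identify its target with $\CF_{fin}\otimes\CH\otimes\CF_{fin}$. For $\xi\in\CH_n$, let $\sfd_p\xi$ be the same tensor regarded as an element of $\CH_{p-1}\otimes\CH\otimes\CH_{n-p}$, and put $\sfd=\sum_p\sfd_p$. By Lemma~\ref{Antipode}(2), $\norm{\sfd_p}\leq C$. The next lemma is a form of a formula of \cite{MS}.

\begin{Lemma}\label{Difference}
For $\xi\in\CF_{fin}$, one has $\partial W_q(\xi)=\sum_k(-1)^kq^{k(k+1)/2}\,\tilde\sfc_k\sfd\xi$.
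\end{Lemma}

\begin{proof}
Work over $\CH\oplus\CH$, and write $f'$ for the copy of $f$ in the second summand. The substitution $f\mapsto(\cos t)f+(\sin t)f'$ commutes with $W_q$. Differentiate at $t=0$ and apply the result to $\Omega$. By Eq.~\eqref{Triple}, in which only $r=s=0$ contributes, we obtain $j(\sfC(q)\partial W_q(\xi))=j(\sfd\xi)$. Here $j$ sends $\alpha\otimes f\otimes\gamma$ to the concatenation of $\alpha$, $f'$ and $\gamma$. As $j$ is injective, $\sfC(q)\partial W_q(\xi)=\sfd\xi$.

By Eq.~\eqref{Split}, the operator $\sfc_l\tilde\sfc_k$ is given by the formula for $\sfc_{k+l}$, with $B_{k+l}(\cdot,\cdot)$ replaced by $B_{k+l}(\cdot,(\jmath_k\otimes1)R_{k,l}\,\cdot)$. So Lemma~\ref{Antipode}(1) shows that $\sum_k(-z)^kq^{\binom k2}\tilde\sfc_k$ is a right inverse of $\sfC(z)$. Since $\sfC(z)-1$ lowers the degree, $\sfC(z)$ is invertible. The result follows on taking $z=q$.
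\end{proof}

\begin{Lemma}\label{Field}
There are linear maps $v_m:\CH\to\CH_{2m+1}$, $m\geq1$, continuous in $q$, with $\norm{v_m}\leq C\rho^m$ and $Sv_m=v_mS$, and with the following property. Put $v=\sum_mv_m$, and let $\delta_q:\CP\to\CB_{q,\theta_1}$ be the derivation with $\delta_qs(f)=v(f)$. Then
\[
\dot\varphi_q(X)=\langle\Omega,\delta_qX\rangle_q,\qquad X\in\CP.
\]
\end{Lemma}

\begin{proof}
For monomials $X,Y$, put $\psi(X,f,Y)=\sum_\CV\chi(\CV)q^{\cro(\CV)-1}B_\CV$. The sum is over the pair partitions of the letters of $Xs(f)Y$, and $\chi(\CV)$ is the number of pairs crossing the pair of the marked letter $s(f)$. Extend $\psi$ linearly. Every crossing involves four letters, so by Eq.~\eqref{Moments},
\begin{equation}\label{Quarter}
\dot\varphi_q(Z)=\frac14\sum_{Z=Xs(f)Y}\psi(X,f,Y)\qquad\text{for every monomial }Z.
\end{equation}

The forms $B_n$ are non degenerate. So there is a unique formal series $v(f)\in\prod_n\CH_n$ with $\varphi_q(v(f)Y)=\frac14\psi(1,f,Y)$ for all $Y\in\CP$. Here we omit $W_q$, and only finitely many components of $v(f)$ contribute to each such expression. Crossings are invariant under rotation. Hence, by Eq.~\eqref{KMS}, neither $\varphi_q(Xv(f)Y)$ nor $\psi(X,f,Y)$ changes when a first letter $s(g)$ of $X$ is removed and $s(A^{-1}g)$ is appended to $Y$. Therefore
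\[
\varphi_q(Xv(f)Y)=\tfrac14\psi(X,f,Y)\qquad\text{for all }X,Y.
\]
With Eq.~\eqref{Quarter}, this gives the formula for $\dot\varphi_q$. Reflection gives $\overline{\psi(1,f,Y)}=\psi(Y^*,Sf,1)$, whence $Sv(f)=v(Sf)$.

It remains to estimate $v$. Suppose the first letter $s(f)$ is paired with $s(g)$, where $Y=Y_1s(g)Y_2$. The pairs crossing this one are those joining $Y_1$ to $Y_2$. The partitions of $Y_1Y_2$ with exactly $k$ such pairs contribute $B_k((Y_1\Omega)^{(k)},(Y_2\Omega)^{(k)})$ to $\varphi_q(Y_1Y_2)$, and they now carry the additional weight $kq^{k-1}$. Consequently,
\[
\psi(1,f,Y)=\big(\langle\Omega,\cdot\rangle\otimes B(f,\cdot)\otimes\langle\Omega,\cdot\rangle\big)\,\sfC'(q)\,\partial Y.
\]
Take $Y=W_q(\xi)$ with $\xi\in\CH_n$ and apply Lemma~\ref{Difference}. The result vanishes unless $n=2m+1$ with $m\geq1$, and then only $\sfd_{m+1}\xi$ contributes. Its modulus is at most
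\[
C\norm f_U\norm\xi_q\sum_{k+l=m,\ l\geq1}l\,|q|^{l-1+k(k+1)/2}D^{m/2}\leq C\rho^m\norm f_U\norm\xi_q.
\]
This bounds $Sv_m(f)=v_m(Sf)$, as required. Continuity in $q$ is clear from the formula.
\end{proof}

For $\xi\in\CF_{fin}$, define
\[
G_q\xi=-\dot W_q(\xi)\Omega-\delta_qW_q(\xi).
\]
Let $G_q^{m,n}:\CH_n\to\CH_m$ be its matrix entries. They are continuous in $q$, and they vanish when $m-n$ is odd.

\begin{Lemma}\label{Generator}
The entries of $G_q$ commute with $S$. For $\xi,\eta\in\CF_{fin}$, one has $\langle\Omega,G_q\xi\rangle_q=0$ and
\begin{equation}\label{Leibniz}
G_q(\xi\star_q\eta)=G_q\xi\star_q\eta+\xi\star_qG_q\eta+\xi\,\dot\star_q\,\eta.
\end{equation}
Moreover, there is $L>0$ such that for $p,q\in I$ and $\eps>0$,
\begin{equation}\label{Scale}
\norm{G_q\xi}_{q,\theta-\eps}\leq L\eps^{-1}\norm\xi_{q,\theta},\qquad\norm\xi_{p,\theta-L|p-q|}\leq\norm\xi_{q,\theta},
\end{equation}
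whenever the weights lie in $[\theta_0,\theta_1]$.
\end{Lemma}

\begin{proof}
The first assertion follows from $Sv=vS$ and $W_q(S\xi)=W_q(\xi)^*$. The second follows by differentiating the constant $\varphi_q(W_q(\xi))$ and using Lemma~\ref{Field}. To get Eq.~\eqref{Leibniz}, differentiate $W_q(\xi\star_q\eta)=W_q(\xi)W_q(\eta)$ and use that $\delta_q$ is a derivation. Taking the vacuum component of Eq.~\eqref{Leibniz}, with $S\xi$ in place of $\xi$, gives
\begin{equation}\label{Skew}
\tfrac d{dq}\langle\xi,\eta\rangle_q=-\langle G_q\xi,\eta\rangle_q-\langle\xi,G_q\eta\rangle_q.
\end{equation}
In particular, $G_q^{m,n}=-(G_q^{n,m})^*$ for $m\neq n$. So it is enough to estimate the entries which do not lower the degree.

Let $\xi\in\CH_n$ and $j\geq0$. Since $\dot W_q$ lowers the degree, only $\delta_qW_q(\xi)$ contributes to $G_q^{n+2j,n}\xi$. Compute it by inserting $v_m$ in the middle factor of the expression in Lemma~\ref{Difference}, and expand by Eq.~\eqref{Triple}. For fixed $p,k,m$, the $(r,s,t)$-term has degree $n+2m-2(k+r+s+t)$. By Eq.~\eqref{NormB}, its norm is at most
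\[
C\,|q|^{k(k+1)/2}D^{k/2}\cdot\rho^m\Lambda^{(r+s)/2}\cdot|q|^{t(2m+1-r-s)}D^{t/2}\norm\xi_q.
\]
The degree is $n+2j$ when $l:=k+r+s+t$ equals $m-j$. Then $2m+1-r-s\geq1$, so the bound is at most $C\rho^{j+l}\Lambda^{l/2}\norm\xi_q$. There are $n$ values of $p$, and $\rho\Lambda^{1/2}<1$. Hence
\[
\Vert G_q^{n+2j,n}\Vert\leq Cn\rho^j\sum_{l\geq0}(l+1)^3(\rho\Lambda^{1/2})^l\leq Cn\rho^j.
\]
As $\rho e^{2\theta_1}<1$, we get $\norm{G_q\xi}_{q,\theta}\leq Cn\norm\xi_{q,\theta}$ for $\xi\in\CH_n$. This yields the first inequality in Eq.~\eqref{Scale}. The case $j=0$ and Eq.~\eqref{Skew} give $|\frac d{dq}\norm\xi_q^2|\leq Cn\norm\xi_q^2$, which yields the second.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{Main}$(1)$]
Since $I$ is connected, it suffices to compare two parameters $p,q$ in a subinterval of $I$ whose length $\ell$ is small compared with $(\theta_1-\theta_0)/L$. By Eq.~\eqref{Scale}, on this subinterval we may use the norms of one fixed parameter, at the cost of $L\ell$ in the weight. After an arbitrarily small further loss, $G_q$ is strongly continuous in $q$, and $\star_q$ is strongly $C^1$. Indeed, this holds on finite tensors, and $G_q$, $\star_q$ and (by Eq.~\eqref{Leibniz}) $\dot\star_q$ are uniformly bounded. We will incur only a bounded number of such losses.

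We solve $\dot\xi=G_q\xi$ by Ovsyannikov's method. Put
\[
V_{q,p}=\sum_{k\geq0}\int_p^qdp_k\int_p^{p_k}dp_{k-1}\cdots\int_p^{p_2}dp_1\;G_{p_k}\cdots G_{p_1}.
\]
Apply Eq.~\eqref{Scale} with a loss of $\eps/k$ for each factor. The changes of parameter cost $L|q-p|$ in total. So the $k$-th term maps $\CB_{p,\theta}$ into $\CB_{q,\theta-\eps-L|q-p|}$ with norm at most
\[
\frac{|q-p|^k}{k!}\Big(\frac{Lk}\eps\Big)^k\leq\Big(\frac{eL|q-p|}\eps\Big)^k.
\]
With $\eps=2eL\ell$ the series converges, and $q\mapsto V_{q,p}\xi$ is a solution with initial value $\xi$. The same estimate, applied to the iterated integral equation, shows that solutions are unique. Hence $V_{q,p}V_{p,q}\xi=\xi$ for $\xi\in\CF_{fin}$.

For $\xi,\eta\in\CF_{fin}$, Eq.~\eqref{Leibniz} shows that $V_{q,p}\xi\star_qV_{q,p}\eta$ is a solution. So it equals $V_{q,p}(\xi\star_p\eta)$. By Lemma~\ref{Generator}, $V_{q,p}$ fixes $\Omega$, preserves the vacuum component, and commutes with $S$ in each degree. Thus $W_p(\xi)\mapsto W_q(V_{q,p}\xi)$ is a state preserving unital $*$-homomorphism from the polynomials in $\Gamma_p(\CH_\R,U_t)$ into $\Gamma_q(\CH_\R,U_t)$. It is isometric because both states are faithful.

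Its range is dense. Indeed, for $\xi\in\CF_{fin}$, the images of the truncations of $V_{p,q}\xi$ converge in norm to $W_q(\xi)$. We obtain a state preserving isomorphism of $C^*$-algebras, which extends to their weak closures in the GNS representations.
\end{proof}

\section{An Exact Cubic Relation}\label{Cubic}

Let $e_1,\dots,e_d$ be an orthonormal basis of the fixed vectors in $\CH_\R$, and let $\CK\subseteq\CH$ be their complex span. Put $N=\{s(e_1),\dots,s(e_d)\}''\subseteq M_q^\varphi$, and identify the elements of $N$ with vectors in $\CF_q(\CK)$. Assume $0<|q|\leq q_0$, and put
\[
\eps=d^{-1/2},\qquad\kappa=\eps/|q|,\qquad x_i=\eps\,s(e_i).
\]
We assume $\kappa\leq1$. \emph{All constants in this section, including those implied by $O(\cdot)$, depend only on $q_0$.} Since $A=1$ on $\CK$, the form $B_k$ has norm one when either argument is restricted to $\CK^{\otimes k}$.

Write $\norm\cdot_2$ for the Hilbert norm of a vector or of a $d$-tuple of vectors. In both cases, put $\norm a_*=\sum_n2^n\Vert a^{(n)}\Vert_2$. The group $O(d)$ acts on $\CF_q(\CK)$. Let $\CI$ be the Banach space of invariant vectors with finite $\norm\cdot_*$. Let $\CE$ be the Banach space of tuples $a$ with finite $\norm\cdot_*$ for which $e_i\mapsto a_i$ is equivariant. Elements of $\CI$ have only even degrees, and elements of $\CE$ only odd degrees. By Schur's lemma, for $a\in\CE$ we have $a^{(1)}\in\C x$ and
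\begin{equation}\label{Schur}
\langle a^{(n)}_i,a^{(n)}_j\rangle=\delta_{ij}\,\eps^2\Vert a^{(n)}\Vert_2^2.
\end{equation}

By Eq.~\eqref{Double}, the elements of $\CI$ and the entries of tuples in $\CE$ lie in $N$, with $\norm k\leq C\norm k_*$ and $(\sum_i\norm{a_i}^2)^{1/2}\leq C\norm a_*$. The adjoint, taken entrywise, is isometric on both spaces. The products $ak=(a_ik)_i\in\CE$, $ka\in\CE$ and $a\cdot b=\sum_ja_jb_j\in\CI$ are bounded by $C$. Put
\[
\{a,b,c\}=\Big(\sum_ja_jb_ic_j\Big)_i.
\]
This product is smaller than the others by a factor $|q|$, as we now show.

\begin{Lemma}\label{Trilinear}
Let $a,b,c\in\CE$.
\begin{enumerate}
\item $\norm{\{a,b,c\}}_*\leq C|q|\norm a_*\norm b_*\norm c_*$.
\item The matrix $[a_jb_i]_{i,j}\in M_d(N)$ has norm at most $C|q|\norm a_*\norm b_*$.
\item The norm of $\sum_ja_j\otimes c_j^{op}$ in $N\otimes_{\min}N^{op}$, and the essential norm of $\zeta\mapsto\sum_ja_j\zeta c_j$ on $\CF_q(\CH)$, are at most $C\eps\norm a_*\norm c_*$.
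\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $a$ and $b$ are homogeneous, of degrees $n$ and $m$. For the moment, let $c$ be any homogeneous tuple of vectors in $\CF_q(\CK)$, not necessarily equivariant. We bound the $(r,s,t)$-term of $\{a,b,c\}$ in three cases.

$(i)$ If $t=0$, its $i$-th entry is a contraction of $b_i$ against $\sum_ja_j\otimes c_j$. The latter has norm $\eps\norm a_2\norm c_2$ by Eq.~\eqref{Schur}. So the term has norm at most $C\eps\norm a_2\norm b_2\norm c_2$.

$(ii)$ If $r+s=m$, the vector $b_i$ is contracted completely against a tensor of norm at most $C\sum_j\norm{a_j}_2\norm{c_j}_2$. So the $i$-th entry is the image of $b_i$ under a fixed operator of Hilbert-Schmidt norm at most $C\norm a_2\norm c_2$. The $b_i$ are orthogonal, of norm $\eps\norm b_2$. We get the same bound as in $(i)$.

$(iii)$ Otherwise $|q|^{t(m-r-s)}\leq|q|$, and the term has norm at most $C|q|\norm a_2\norm b_2\norm c_2$.

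As $\eps\leq|q|$, the last bound holds in all cases. Summing it against $4^{-(r+s+t)}$ proves (1). The matrix in (2) acts on $\CF_q(\CK)^d$ as $c\mapsto\{a,b,c\}$. Each $(r,s,t)$-term shifts the degree of $c$ by a fixed amount, and there are at most $(n+1)^2(m+1)\leq C2^{n+m}$ of them. This proves (2).

For (3), let $c\in\CE$ have degree $p$. By Eq.~\eqref{Double}, the operator $\sum_ja_j\otimes c_j^{op}$ on $\CF_q(\CK)\otimes\CF_q(\CK)$ is a sum of $(n+1)(p+1)$ terms. Each shifts the two degrees by fixed amounts and is a contraction against $\sum_ja_j\otimes c_j$. So each has norm at most $C\eps\norm a_2\norm c_2$.

The same applies to the terms with $t=0$ in the expansion of $\zeta\mapsto\sum_ja_j\zeta c_j$. Each of the finitely many terms with $t\geq1$ has norm at most $C|q|^{l-r-s}\norm a_2\norm c_2$ on $\CH_l$. It is therefore compact, as $\CH$ is finite dimensional.
\end{proof}

For a vector $k$ and a tuple $c$ in $\CF_q(\CK)$, put
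\[
\iota k=(\eps\,e_i\otimes k)_i,\qquad\pi c=\eps\sum_jc_q(e_j)^*c_j.
\]
The maps $\iota$ and $\pi$ are mutually adjoint and bounded by $C$. They raise and lower the degree by one, respectively, and $\iota\CI\subseteq\CE$, $\pi\CE\subseteq\CI$.

\begin{Lemma}\label{Approx}
The following identities between real linear maps hold, with errors measured in the operator norm for either $\norm\cdot_2$ or $\norm\cdot_*$:
\begin{align*}
\textstyle\sum_jx_j\zeta x_j&=q^\sfN\zeta+O(\eps),&\{x,x,c\}&=q\,\iota\pi c+O(\eps),\\
xk&=\iota k+O(\eps),&x\cdot c&=\pi c+O(\eps),\\
\pi\iota k&=k+O(\eps),&\pi\big((\iota k)^*\big)&=q^\sfN k^*+O(\eps).
\end{align*}
In the first identity, $\zeta$ may range over $\CF_q(\CH)$.
\end{Lemma}

\begin{proof}
In the first line, the main terms are the $(0,0,1)$-terms of Eq.~\eqref{Triple}. The other terms are covered by the arguments $(i)$ and $(ii)$ above. In the second line, the errors are $\eps R_{1,n-1}k$ for $k$ of degree $n$, and $\eps\sum_je_j\otimes c_j$. All these errors shift the degree by at most two, so the estimates hold for both norms. Taking $\zeta=1$ gives $x\cdot x=1+O(\eps)$. The third line now follows from $x\cdot(xk)=(x\cdot x)k$ and $x\cdot(xk)^*=\sum_jx_jk^*x_j$.
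\end{proof}

\begin{Theorem}\label{Solution}
There is $\kappa_0=\kappa_0(q_0)>0$ such that, if $\kappa\leq\kappa_0$, there are self-adjoint $y_1,\dots,y_d\in N$ and an element $\nu\in N$ with $\norm\nu\leq C\kappa$ satisfying
\begin{equation}\label{Relation}
\sum_jy_j^2=1,\qquad\sum_jy_jy_iy_j=q\,(y_i+y_i\nu+\nu^*y_i),\quad1\leq i\leq d.
\end{equation}
Moreover, the operator $\Phi\zeta=\sum_jy_j\zeta y_j$ on $\CF_q(\CH)$ satisfies $\Vert\Phi-q^\sfN\Vert\leq C\kappa$, and each of
\[
\norm{[y_jy_i-qy_iy_j]_{i,j}},\qquad\Big\Vert\sum_jy_j\otimes y_j^{op}\Big\Vert_{\min},\qquad\norm\Phi_{ess}
\]
is at most $C\eps$.
\end{Theorem}

\begin{proof}
Let $Z$ be the real Banach space of pairs $(h,\nu)\in\CE\oplus\CI$ with $h=h^*$ and $\nu^{(0)}\in\R$. With $y=x+h$, define $F:Z\to Z$ by
\[
F(h,\nu)=\Big(q^{-1}\{y,y,y\}-y-y\nu-\nu^*y,\quad x\cdot h+\tfrac12(x\cdot x+h\cdot h-1)\Big).
\]
A zero of $F$ solves Eq.~\eqref{Relation}, since the second component plus its adjoint is $y\cdot y-1$. By Lemma~\ref{Trilinear}(1), $F$ is a polynomial map of degree three whose multilinear coefficients are $O(1)$. By Lemma~\ref{Approx}, $F(0)=O(\kappa)$. Since $\{h,x,x\}=\{x,x,h\}^*$, the same lemma shows that $F'(0)=F_0+O(\kappa)$, where
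\[
F_0(h,\nu)=\big((q^{\sfN-1}-1)h+\iota k+(\iota k)^*,\ \pi h\big),\qquad k=\pi h-\nu.
\]

We construct an approximate right inverse of $F_0$. Let $(f,g)\in Z$, and write $f^{(1)}=\lambda x$ with $\lambda\in\R$. Put $k^{(0)}=\lambda/2$ and $h^{(1)}=g^{(0)}x$. For even $n\geq2$, define $k^{(n)}$ and $h^{(n+1)}$ by
\begin{align*}
k^{(n)}+q^n(k^{(n)})^*&=(1-q^n)g^{(n)}+\pi f^{(n+1)},\\
(1-q^n)h^{(n+1)}&=\iota k^{(n)}+(\iota k^{(n)})^*-f^{(n+1)}.
\end{align*}
These equations are uniquely solvable with uniform bounds, because $|q^n|\leq q_0^2$. Put $\nu=\pi h-k$ and $L(f,g)=(h,\nu)$. Then $L:Z\to Z$ is real linear and $\norm L=O(1)$. The first component of $F_0L(f,g)$ is $f$. By the third line of Lemma~\ref{Approx}, the second is $g$ up to an error $O(\eps)\norm{(f,g)}$. Hence $F'(0)L=1+O(\kappa)$.

The map $u\mapsto u-F(Lu)$ is therefore $O(\kappa)$ at the origin, and its derivative is $O(\kappa+\norm u)$ on the unit ball. For small $\kappa$, it is a strict contraction of a ball of radius $O(\kappa)$ into itself. Its fixed point gives a zero of $F$ with $\norm h_*+\norm\nu_*=O(\kappa)$.

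By Lemma~\ref{Approx}, the matrix $[x_jx_i-qx_ix_j]_{i,j}$ has norm $O(\eps)$. Replacing $x$ by $y$ changes $[x_jx_i]_{i,j}$ by $O(|q|\kappa)=O(\eps)$, by Lemma~\ref{Trilinear}(2). It changes $q[x_ix_j]_{i,j}$, which is $q$ times a column times a row, by $O(|q|\kappa)$ as well. The other two bounds by $C\eps$ follow from Lemma~\ref{Trilinear}(3). Finally, $\Phi$ is within $O(\norm h_*)$ of $\zeta\mapsto\sum_jx_j\zeta x_j$, hence within $O(\kappa)$ of $q^\sfN$.
\end{proof}

\section{Rigidity}\label{Rigidity}

We isolate the properties of the elements just constructed.

\begin{Definition}\label{Rigid}
Let $(M,\tau)$ be a tracial von Neumann algebra, and let $q,\gamma$ be real numbers with $0<10\gamma<|q|<1$. Self-adjoint elements $y_1,\dots,y_d\in M$ form a \emph{rigid system} if the following hold, where $\Phi\zeta=\sum_jy_j\zeta y_j$ on $L^2(M)$.
\begin{enumerate}
\item[(a)] Eq.~\eqref{Relation} holds for some $\nu\in M$ with $\norm\nu\leq\frac14$.
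\item[(b)] $\norm{[y_jy_i-qy_iy_j]_{i,j}}\leq\gamma$.
\item[(c)] $\Vert\sum_jy_j\otimes y_j^{op}\Vert_{\min}\leq\gamma$ and $\norm\Phi_{ess}\leq\gamma$.
\item[(d)] $\Phi\leq1-4\gamma$ on $L^2(M)\ominus\C1$.
\end{enumerate}
\end{Definition}

For any tracial $M_1$, the $M$-bimodule $L^2(M*M_1)\ominus L^2(M)$ is a multiple of the coarse bimodule. So $\Phi$ has norm at most $\gamma$ on it. Hence \emph{a rigid system in $M$ remains rigid in $M*M_1$}.

\begin{Theorem}\label{NoRigid}
The factor $L(\F_\infty)$ contains no rigid system.
\end{Theorem}

Suppose that $y$ is a rigid system in $M=L(\F_\infty)$. Realize $M$ as $\Gamma_0(\ell^2_\R\oplus0)''$ inside $\widetilde M=\Gamma_0(\ell^2_\R\oplus\ell^2_\R)''=M*M$, and let $\E:\widetilde M\to M$ be the trace preserving expectation. Let $\alpha_t$ be the automorphism induced by rotation through the angle $t$, and $\beta$ the one induced by $1\oplus(-1)$. Then $\beta\alpha_t=\alpha_{-t}\beta$ and $\E\beta=\E$, and $\alpha_{\pi/2}(M)$ is the second copy of $M$.

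From now on $\Phi$ acts on $L^2(\widetilde M)$, where (c) and (d) still hold. By functional calculus on $L^2(M)$, there is a compact operator $\Phi_c$ with
\begin{equation}\label{Compact}
\Phi_c=\Phi_c\E,\qquad\norm{\Phi-\Phi_c}\leq\gamma.
\end{equation}
Suppressing $t$ where convenient, put
\[
w_j=\alpha_t(y_j),\qquad w_j'=\alpha_{-t}(y_j),\qquad T_t\zeta=\sum_jw_j'\zeta w_j,\qquad\Phi_t=\alpha_t\Phi\alpha_{-t}.
\]
The operators $T_t$ and $\Phi_t$ are self-adjoint contractions on $L^2(\widetilde M)$. As $t\to0$, the operator $T_t$ tends to $\Phi$ strongly, though perhaps not in norm. The next lemma bounds the failure of norm convergence.

\begin{Lemma}\label{Continuity}
For $\zeta\in L^2(\widetilde M)$,
\begin{equation}\label{CS}
|\langle\zeta,T_t\zeta\rangle|^2\leq\big\langle|\zeta^*|,\Phi_{-t}|\zeta^*|\big\rangle\,\big\langle|\zeta|,\Phi_t|\zeta|\big\rangle.
\end{equation}
Moreover, $\limsup_{t\to0}\norm{T_t-\Phi}\leq2\gamma$.
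\end{Lemma}

\begin{proof}
Write $\zeta=u|\zeta|$ with $u$ unitary. Then
\[
\langle\zeta,T_t\zeta\rangle=\sum_j\tau\big((|\zeta|^{1/2}u^*w_j'u|\zeta|^{1/2})(|\zeta|^{1/2}w_j|\zeta|^{1/2})\big),
\]
and Eq.~\eqref{CS} is the Cauchy-Schwarz inequality.

For $R>0$, let $m(R)$ be the supremum of $\norm{\Phi_c\xi}_2$ over all $\xi$ with $\norm\xi_2\leq1$ and $\norm\xi_1\leq1/R$. By compactness, $m(R)\to0$ as $R\to\infty$. Let $\zeta$ be a unit vector, and put $\zeta_0=\zeta\,1_{[0,R]}(|\zeta|)$ and $\zeta_1=\zeta-\zeta_0$. Then $\norm{\zeta_1}_1\leq1/R$. Since $\alpha_t$ preserves both norms, Eqs.~\eqref{Compact} and \eqref{CS} give $|\langle\zeta_1,T_t\zeta_1\rangle|\leq\gamma+m(R)$ for every $t$, including $t=0$. On the other hand,
\[
\norm{(T_t-\Phi)\zeta_0}_2\leq2R\sum_j\norm{\alpha_t(y_j)-y_j}_2.
\]
Since $T_t-\Phi$ is self-adjoint, it follows that
\[
\norm{T_t-\Phi}\leq2\gamma+2m(R)+4R\sum_j\norm{\alpha_t(y_j)-y_j}_2.
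\]
Let $t\to0$, and then $R\to\infty$.
\end{proof}

By this lemma and (d), for small $t$ the compression of $T_t$ to $L^2(\widetilde M)\ominus\C1$ is at most $1-\gamma$. Also $T_t1\to1$. So the spectrum of $T_t$ in $(1-\gamma,1]$ consists of one simple eigenvalue $\mu=\mu_t$, and $\mu\to1$. Let $\eta=\eta_t$ be the normalized projection of $1$ onto its eigenspace. Then $\eta\to1$ in $L^2$.

Put $\zeta_i=\eta w_i-w_i'\eta$ and $\sigma^2=\sum_i\norm{\zeta_i}_2^2$. Since $\sum_iy_i^2=1$,
\begin{equation}\label{Harmonic}
\sigma^2=2(1-\mu),\qquad\sum_i\zeta_iw_i=\tfrac12\sigma^2\eta=-\sum_iw_i'\zeta_i.
\end{equation}
The anti-unitary $\CJ\xi=\beta(\xi)^*$ fixes $1$ and commutes with $T_t$. Hence $\CJ\eta=\eta$ and $\CJ\zeta_i=-\zeta_i$. In particular, $\E\zeta_i$ is skew-adjoint.

Finally, write $\eta=u|\eta|$ with $u$ unitary, and $|\eta|=\tau(|\eta|)+k$. By Eq.~\eqref{CS} and (d), $\mu^2\leq1-4\gamma\norm k_2^2$. Thus
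\begin{equation}\label{Modulus}
4\gamma\norm k_2^2\leq\sigma^2.
\end{equation}
It follows that $|\eta|\to1$ and $u\to1$ in $L^2$.

In the next two lemmas, limits are taken along a sequence $t\to0$ on which $\sigma\neq0$, assuming that there is one.

\begin{Lemma}\label{Upper}
For each $i$, $\sigma^{-1}\E\zeta_i\to0$ weakly. Consequently,
\[
\limsup\sigma^{-2}\Big|\sum_i\langle\zeta_i,T_t\zeta_i\rangle\Big|\leq3\gamma.
\]
\end{Lemma}

\begin{proof}
By Eq.~\eqref{Modulus}, any subsequence has a further subsequence on which $\zeta_i/\sigma\to\omega_i$ and $k/\sigma\to k_\infty=k_\infty^*$ weakly in $L^2$. We show that $\E\omega_i=0$. With $w_i''=u^*w_i'u$, we have
\[
u^*\zeta_i=\tau(|\eta|)(w_i-w_i'')+kw_i-w_i''k.
\]
The first summand is self-adjoint. The bounded sequences $u$, $w_i$ and $w_i''$ converge $*$-strongly to $1$, $y_i$ and $y_i$. Dividing by $\sigma$ and passing to the limit, we see that $\omega_i-[k_\infty,y_i]$ is self-adjoint. Hence so is $\E\omega_i-[\E k_\infty,y_i]$. But both terms of this difference are skew-adjoint, so $\E\omega_i=[\E k_\infty,y_i]$.

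By Eq.~\eqref{Harmonic}, $\sum_iy_i\omega_i=0$. Applying $\E$ gives $\Phi(\E k_\infty)=\E k_\infty$. By (d), $\E k_\infty$ is a scalar, and so $\E\omega_i=0$.

It follows that $\Phi_c\zeta_i/\sigma\to0$ in norm. Now use Eq.~\eqref{Compact} and Lemma~\ref{Continuity}.
\end{proof}

\begin{Lemma}\label{Lower}
One has $\liminf\sigma^{-2}\big|\sum_i\langle\zeta_i,T_t\zeta_i\rangle\big|\geq\frac12|q|-2\gamma$.
\end{Lemma}

\begin{proof}
For $a\in M$, put $\delta(a)=\eta\alpha_t(a)-\alpha_{-t}(a)\eta$. Then $\delta(y_i)=\zeta_i$ and $\delta(ab)=\delta(a)\alpha_t(b)+\alpha_{-t}(a)\delta(b)$. For fixed $a$, also $\norm{\delta(a)}_2\to0$. Applying $\delta$ to the cubic relation gives
\begin{multline*}
T_t\zeta_i+\sum_j\zeta_jw_iw_j+\sum_jw_j'w_i'\zeta_j\\
=q\big(\zeta_i+\zeta_i\alpha_t(\nu)+\alpha_{-t}(\nu^*)\zeta_i\big)+q\big(w_i'\delta(\nu)+\delta(\nu^*)w_i\big).
\end{multline*}
Take the inner product with $\zeta_i$ and sum over $i$. By (b) and Eq.~\eqref{Harmonic},
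\[
\Big|\sum_{i,j}\langle\zeta_i,w_j'w_i'\zeta_j\rangle\Big|\leq|q|\Big\Vert\sum_jw_j'\zeta_j\Big\Vert_2^2+\gamma\sigma^2\leq\sigma^4+\gamma\sigma^2.
\]
Taking adjoints gives the same bound for $\sum_{i,j}\langle\zeta_i,\zeta_jw_iw_j\rangle$. On the right side, the first bracket contributes at least $\frac12|q|\sigma^2$ in modulus, since $\norm\nu\leq\frac14$. By Eq.~\eqref{Harmonic}, the second contributes at most $\sigma^2(\norm{\delta(\nu)}_2+\norm{\delta(\nu^*)}_2)=o(\sigma^2)$. As $\sigma\to0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{NoRigid}]
Since $|q|>10\gamma$, Lemmas~\ref{Upper} and \ref{Lower} contradict each other. Hence $\sigma=0$ for all small $t$. By Eq.~\eqref{Modulus}, $\eta$ is then unitary, and $\alpha_t(y_j)=\eta^*\alpha_{-t}(y_j)\eta$ for all $j$. So the tuple $\alpha_{2t}(y)$ is unitarily conjugate to $y$ in $\widetilde M$. By iteration, so is $\alpha_{2nt}(y)$ for every $n$.

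Taking $t=\pi/(4n)$ with $n$ large, we find a unitary $v\in\widetilde M$ with $\alpha_{\pi/2}(y_j)=v^*y_jv$. Thus $\sum_jy_jv\,\alpha_{\pi/2}(y_j)=v$. But $L^2(M*M)$, with the first copy of $M$ acting on the left and the second on the right, is a multiple of the coarse bimodule. So (c) gives $1\leq\gamma$, a contradiction.
\end{proof}

\section{Non-isomorphism}\label{NonIso}

\begin{Theorem}\label{Centralizer}
For every $q_0\in(0,1)$ there is $K(q_0)$ such that, if $|q|\leq q_0$ and $q^2d\geq K(q_0)$, then $M_q^\varphi$ is a non amenable $\mathrm{II}_1$ factor with $(M_q^\varphi)'\cap M_q=\C1$, and
\[
M_q^\varphi*L(\F_\infty)\not\cong L(\F_\infty).
\]
In particular, $M_q^\varphi$ is not an interpolated free group factor.
\end{Theorem}

\begin{proof}
Recall that $\kappa=(q^2d)^{-1/2}$ and $\eps=|q|\kappa$. Take $y$ and $C$ from Thm.~\ref{Solution}, and put $\gamma=C\eps$. Choose $K(q_0)$ so large that $\kappa\leq\kappa_0$, $C\kappa<\frac1{10}$ and $q_0+5C\kappa\leq1$. Then $10\gamma<|q|$ and $\norm\nu\leq\frac14$. On $\CF_q(\CH)\ominus\C\Omega$, the norm of $\Phi$ is at most $q_0+C\kappa\leq1-4\gamma$. Since $L^2(M_q^\varphi)$ reduces $\Phi$, the $y_i$ form a rigid system in $M_q^\varphi$.

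An element of $M_q$ commuting with the $y_i$ is fixed by $\Phi$, hence scalar. So $(M_q^\varphi)'\cap M_q=\C1$, and $M_q^\varphi$ is a finite factor. It is not amenable, since $\norm\Phi=1$ while $\Vert\sum_jy_j\otimes y_j^{op}\Vert_{\min}<1$.

The system remains rigid in $M_q^\varphi*L(\F_\infty)$. By Thm.~\ref{NoRigid}, this algebra is not isomorphic to $L(\F_\infty)$. The last assertion follows because $L(\F_r)*L(\F_\infty)\cong L(\F_\infty)$ for $1<r\leq\infty$ \cite{Dyk94,Rad}.
\end{proof}

To pass from the centralizer to $M_q$, we use two known results on a free Araki-Woods factor $Q$ with its free quasi free state $\psi$.

\noindent$\bullet$ If $\phi$ is a faithful normal state on $Q$ and $Q^\phi$ is not amenable, then some non zero corner of $Q^\phi$ is isomorphic to a corner of $Q^\psi$. This is contained in \cite[Thm.~5.1]{HSV}.

\noindent$\bullet$ The algebra $Q^\psi$ is either abelian or isomorphic to $L(\F_n)$ with $2\leq n\leq\infty$. Indeed, it is the centralizer of the almost periodic part \cite[Rem.~5.2]{HSV}. If the representation is non trivial on that part, this centralizer is $L(\F_\infty)$; see \cite[\S6]{Shl} and \cite{Dyk97}.

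\begin{proof}[Proof of Thm.~\ref{Main}$(2)$]
By Thm.~\ref{Centralizer}, $M_q$ is a factor. Suppose it is isomorphic to a free Araki-Woods factor. By the two results above, $M_q^\varphi$ is then an amplification of some $L(\F_n)$. So it is an interpolated free group factor \cite{Dyk94,Rad}, which contradicts Thm.~\ref{Centralizer}.

Suppose instead that $M_q$ is an interpolated free group factor. The density of $\varphi$ with respect to the trace is affiliated with the center of $M_q^\varphi$, hence scalar. So $M_q=M_q^\varphi$, and we reach the same contradiction.
\end{proof}

Cor.~\ref{Tracial} is the case $A=1$ of Thm.~\ref{Main}.

\begin{Remark}\label{Open}
Cor.~\ref{Tracial} determines the threshold only up to a constant factor. We do not know what happens for $1\leq q^2d<K(q_0)$, and we do not claim that the constant $1$ is optimal. The constant $K(q_0)$ given by our proof tends to infinity as $q_0\to1$. So the case of fixed $d$ and $|q|$ close to $1$ remains open. In the non tracial case, part (2) of Thm.~\ref{Main} requires many fixed vectors and says nothing about ergodic representations.
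\end{Remark}

\end{document}
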